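\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}
\usepackage[hmargin=2.4cm,vmargin=2.4cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\nb}{\nabla}
\newcommand{\pr}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\ga}{\gamma}
\newcommand{\ls}{\lesssim}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\dd}{\operatorname{div}\operatorname{div}}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\title{Borderline regularity in Onsager's conjecture for the SQG equation}
\author{Claude}
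\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct weak solutions of the SQG equation that do not conserve the Hamiltonian and for which $|\nb|^{-1/2}\theta$ has modulus of continuity $r^{1/2}\exp(C\sqrt{\log(1/r)})$. A single solution therefore lies in every H\"older class below the Onsager threshold. With the same loss, smaller than any power, any two mean zero states of H\"older regularity up to the threshold can be joined by a solution in any prescribed time. We also prove an h-principle in the borderline class, and all results persist under critical and supercritical dissipation. The proof uses no Newton iteration.
\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this paper is the surface quasi-geostrophic (SQG) equation on $\T^2=(\R/2\pi\Z)^2$,
\begin{equation}\label{eq:sqg}
\pr_t\theta+\nb\cdot(\theta u)=0,\qquad u=T\theta=\nb^\perp|\nb|^{-1}\theta .
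\end{equation}
It governs the boundary temperature of a rapidly rotating stratified fluid, and it has served since \cite{CMT} as a two-dimensional analogue of the 3D Euler equations. Its smooth solutions conserve
\begin{enumerate}
\item the \emph{Hamiltonian} $\frac12\int(|\nb|^{-1/2}\theta)^2\,dx$, and
\item the \emph{Casimirs} $\int F(\theta)\,dx$.
\end{enumerate}
The nonlinearity makes sense as soon as the Hamiltonian is finite (see \cite{Marchand} and Section~\ref{sec:div}), so one can ask how much regularity the first law needs. The generalized Onsager conjecture places the threshold at $\theta\in C^0$, which corresponds to half a derivative on $|\nb|^{-1/2}\theta$. Conservation for $\theta\in L^3_{t,x}$ was proved in \cite{IV}. Non-conservative solutions with $|\nb|^{-1/2}\theta\in C_tC^\alpha$ were built by convex integration for $\alpha<3/10$ in \cite{BSV,IM}, and for each $\alpha<1/2$ by Isett and Looi \cite{IL} and by Dai, Giri and Radu \cite{DGR}.

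Three comments describe what these results leave open.
\begin{enumerate}
\item The exponent $\alpha$ is chosen first and the solution depends on it. Each solution is thus only known to have a regularity that misses the threshold by a fixed power of the frequency.
\item For the 3D Euler equations, Isett \cite{Iend} removed the corresponding power loss. His solutions have modulus of continuity $r^{1/3}\exp\big(C\sqrt{\log(1/r)\log\log(1/r)}\big)$. He also suggested that for several other equations, SQG among them, the double logarithm should not be needed.
\item The problem of an asymptotic endpoint theorem for SQG is raised in the introduction of \cite{IL}. The obstacle identified there is that the Newton step, which comes from \cite{GR}, requires the frequencies to grow double exponentially.
\end{enumerate}

Our first theorem solves this problem, without the double logarithm. Below, $P_k$ is the Littlewood--Paley projection to frequencies of size $2^k$, and $B$ is an absolute constant.

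\begin{thm}[Borderline regularity]\label{thm:main}
There is a nonzero weak solution of \eqref{eq:sqg} with compact support in time such that
\begin{equation}\label{eq:border}
\|P_k\theta(t)\|_{C^0}\le Ce^{B\sqrt k}\qquad\text{for all $t$ and all $k\ge0$.}
\end{equation}
It does not conserve the Hamiltonian. The function $v=|\nb|^{-1/2}\theta$ belongs to $C_tC^\alpha$ for all $\alpha<1/2$ simultaneously, and
\begin{equation}\label{eq:modulus}
|v(t,x+h)-v(t,x)|\le C|h|^{1/2}\exp\big(2B\sqrt{\log(1/|h|)}\big),\qquad 0<|h|\le\tfrac12 .
\end{equation}
\end{thm}

The second theorem says that, once this loss is allowed, the equation imposes no relation between the states at two different times. The states need not be smooth.

\begin{thm}[Two-point problem]\label{thm:two}
Let $s<1/2$, and let $\omega_k\ge1$ satisfy $\omega_k\le\omega_{k+1}\le2^s\omega_k$. Let $f_0,f_1$ be distributions of mean zero with $\sup_k\omega_k^{-1}\|P_kf_i\|_{C^0}<\infty$. For every $t_*>0$ there is a weak solution of \eqref{eq:sqg} on $[0,t_*]$ such that $|\nb|^{-1/2}\theta$ is continuous,
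\[
\theta(0)=f_0,\qquad\theta(t_*)=f_1,\qquad \|P_k\theta(t)\|_{C^0}\le C\omega_ke^{B\sqrt k}.
\]
The solution is smooth on an open set of times of full measure.
\end{thm}

\begin{thm}[h-Principle]\label{thm:h}
Let $f\in C_c^\infty((0,t_*)\times\T^2)$ have spatial mean zero at every time. There are weak solutions $\theta_n$, compactly supported in $(0,t_*)$ and each satisfying \eqref{eq:border} with its own constant $C$, such that $|\nb|^{-1/2}\theta_n\rightharpoonup|\nb|^{-1/2}f$ weak-$*$ in $L^\infty_{t,x}$.
\end{thm}

\begin{thm}[Dissipation]\label{thm:diss}
For $0<\ga\le1$ and $\nu\in\R$, Theorems~\ref{thm:main}--\ref{thm:h} also hold for
\begin{equation}\label{eq:diss}
\pr_t\theta+\nb\cdot(\theta\,T\theta)+\nu|\nb|^\ga\theta=0 .
\end{equation}
\end{thm}

Taking $\omega_k=1$ in Theorem~\ref{thm:two} shows that every bounded datum of mean zero has infinitely many solutions in the class \eqref{eq:border}. Taking $\omega_k=2^{(1/2-\alpha)k}$ covers all data with $|\nb|^{-1/2}f_i\in C^\alpha$, $0<\alpha<1/2$. The result of \cite{IL} on the initial value problem concerns smooth data and a fixed exponent. It is recovered in the class \eqref{eq:border} by following the classical solution for a while and then joining it to zero. In the critical case $\ga=1$ of \eqref{eq:diss}, the space $L^\infty$ is scale invariant, so Theorem~\ref{thm:diss} gives nonuniqueness within a factor $e^{B\sqrt k}$ of that space. For flexibility on the scale of Lebesgue spaces we refer to \cite{BJN}.

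We do not reach the exact endpoint, which would be \eqref{eq:border} with $B=0$; see Remark~\ref{rem:end}. We also prove nothing about the second conjecture stated in \cite{IL}, on the Casimirs and the exponent $1/3$.

The proof rests on the following ideas.
\begin{enumerate}
\item \emph{Errors are jumps.} An approximate solution is a sequence of exact solutions with small jumps between them. Each jump is treated as a separate steering problem, with its own length and time scales.
\item \emph{The remainder is postponed.} Waves in different directions must not overlap, so we use two waves, one after the other. They remove only most of the jump. The remainder is far too large to be handled at the frequency of the waves, and in \cite{GR,IL,DGR} the analogous error is reduced by Newton's method before any wave is added. We instead let the exact equation carry it until the waves have gone. It is then a smaller jump of the original kind.
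\item \emph{Everything is analytic in space.} Postponing a remainder infinitely often uses infinitely many derivatives. In a space of analytic functions this costs only a fixed fraction of the radius each time. Nothing is mollified, so no power of the frequency is lost.
\item \emph{No logarithm is lost.} Singular integrals are applied only to single dyadic blocks or in combination with a derivative. In particular, the second order anti-divergence of the difference of two solutions is controlled by a linear equation that loses exactly one derivative.
\end{enumerate}

Several ingredients are due to others. Convex integration for continuous flows begins with \cite{DLS}, and the gluing of exact solutions is from \cite{Isett}. Separating waves in time comes from \cite{CL,GR}, and wild solutions that are smooth at most times appear in \cite{BCV}. The double divergence form of the nonlinearity goes back to \cite{BSV,IM}. Our expansion of the interaction of a wave with itself is a version of the microlocal lemmas of \cite{IV,IM}. That pure time derivatives can replace advective derivatives for SQG was observed in \cite{BHP} and used in \cite{IL}. The only result we quote without proof, apart from basic Fourier analysis, is the abstract Cauchy--Kovalevskaya theorem.

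\subsection{Notation}\label{sec:notation}

We prove all four theorems together by working with \eqref{eq:diss} for $|\nu|\le1$. The rescaling $\theta\mapsto\mu^{-1}\theta(t/\mu)$ reduces the general case to this one. The word \emph{solution} refers to \eqref{eq:diss}, and solutions have mean zero. The notation $X\ls Y$ means $X\le CY$ with $C$ absolute, apart from a possible dependence on $\ga$ when $\nu\ne0$. Put
\[
\NN(f,g)=\tfrac12\nb\cdot(f\,Tg+g\,Tf).
\]
This form extends continuously from $H^{-1/2}\times H^{-1/2}$ to distributions (Section~\ref{sec:div}). A \emph{weak solution} is a $\theta\in C_tH^{-1/2}$ with $\pr_t\theta+\NN(\theta,\theta)+\nu|\nb|^\ga\theta=0$ in the sense of distributions.

A \emph{tensor} is a symmetric trace-free $2\times2$ matrix field. The operator $\RR=2\nb\otimes\nb\Delta^{-2}-\mathrm{Id}\,\Delta^{-1}$ maps a function $f$ of mean zero to a tensor with $\dd\RR f=f$. We write $p\odot q=\frac12(p\otimes q+q\otimes p)$ and $p^\perp=(-p_2,p_1)$.

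The projection $P_{\le k}$ has symbol $\chi(2^{-k}\xi)$, where $\chi$ is smooth, radial, equal to $1$ on $|\xi|\le1$ and supported in $|\xi|\le2$. We set $P_k=P_{\le k}-P_{\le k-1}$, so that $f=\sum_{k\ge0}P_kf$ when $f$ has mean zero.

For a function that extends holomorphically to $\{x+iy:|y|<r\}$, let $\|f\|_r$ be the supremum of the extension over this strip, and let $\|f\|_0=\|f\|_{C^0}$. For scalars of mean zero we also use
\[
|f|_r=\|f\|_r+\|Tf\|_r .
\]
Time dependent analytic functions are assumed jointly continuous, and a bound on their norm is understood to hold at each time. Except for the complex waves of Section~\ref{sec:waves}, all functions are real on $\T^2$.

Convolution in $x$ acts on each slice $\{y=\mathrm{const}\}$, so a kernel of bounded $L^1$ norm is bounded for every $\|\cdot\|_r$. Let $0\le r'<r\le1$ and $d=r-r'$. Cauchy's estimates give $\|\nb^jf\|_{r'}\ls_jd^{-j}\|f\|_r$, and therefore
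\begin{equation}\label{eq:LP}
\|P_kf\|_{r'}\ls_j(1+2^kd)^{-j}\|f\|_r\qquad\text{for every }j\ge0 .
\end{equation}
Summing over $k$ shows that a multiplier $m$ which is smooth away from $0$ and homogeneous of degree $\beta>0$ satisfies
\begin{equation}\label{eq:mult}
\|m(D)f\|_{r'}\ls_md^{-\beta}\|f\|_r .
\end{equation}
By Bernstein's inequality, $\|f\|_r\ls\|f\|_0$ if $f$ has frequencies of size $O(1/r)$. Finally, \eqref{eq:LP} and \eqref{eq:mult} show that a tensor with $\|Y\|_r\le ar^2$ satisfies
\begin{equation}\label{eq:bump}
\|P_k\dd Y\|_0\ls a\min\{2^kr,(2^kr)^{-1}\}^2,\qquad\||\nb|^{-1/2}\dd Y\|_0\ls ar^{1/2}.
\end{equation}

\section{The main lemma}

\begin{defn}
A scalar $\theta$ of mean zero and a tensor $R$ form an \textbf{SQG--Reynolds flow} if
\[
\pr_t\theta+\NN(\theta,\theta)+\nu|\nb|^\ga\theta=\dd R .
\]
\end{defn}

The next definition involves a small constant $c_1$, which is fixed in Section~\ref{sec:glue}.

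\begin{defn}
An \textbf{$(\ell,A,\rho)$-arc} consists of an interval $I=[t_0,t_1]$, a solution $\theta$ on $I$, and a time independent tensor $J$, such that
\[
|I|\ge c_1\ell/A,\qquad|\theta|_\ell\le A,\qquad\|J\|_\ell\le\rho A\ell^2 .
\]
Its \textbf{initial state} is $\theta(t_0)+\dd J$, and its \textbf{final state} is $\theta(t_1)$. A \textbf{chain} is a finite sequence of arcs on consecutive intervals in which the final state of each arc is the initial state of the next.
\end{defn}

Thus $\ell$ is a length scale, $A$ is an amplitude, $\ell/A$ is the turnover time, and $\rho$ is the size of the jump relative to the amplitude.

\begin{lem}[Main Lemma]\label{lem:main}
There are constants $\ka,K\ge2$ with the following property. Let $([t_0,t_1],\theta,J)$ be an $(\ell,A,\rho)$-arc with
\begin{equation}\label{eq:adm}
\ell\le1,\qquad A^{-1}\le\rho\le1,
\end{equation}
and put $\tau=\ell/(\ka A)$. Then $6\tau\le t_1-t_0$. There are a number $\ell'\le\rho\ell/32$ and a chain on $[t_0,t_1]$, with the same initial and final states as the arc, which consists of
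\begin{enumerate}[label=\rm(\roman*)]
\item finitely many $(\ell',KA,\rho/2)$-arcs covering $[t_0,t_0+2\tau]$, followed by
\item one $(\ell/32,A,\rho)$-arc on $[t_0+2\tau,t_1]$ whose solution is $\theta$.
\end{enumerate}
The solution of each arc in {\rm(i)} has the form $\theta+\dd(Y+Y')$, where
\begin{equation}\label{eq:incr}
\|Y\|_{\ell/32}\ls\rho A\ell^2,\qquad\|Y'\|_{\ell'}\ls KA(\ell')^2 .
\end{equation}
\end{lem}

\begin{rem}
All the new arcs satisfy \eqref{eq:adm}, so the lemma can be iterated. After $g$ steps of type (i), the amplitude has grown by $K^g$ and the length scale has shrunk by at least $2^{g(g-1)/2}$. This is the source of the factor $e^{B\sqrt k}$. Steps of type (ii) do not increase the amplitude.
\end{rem}

\begin{rem}\label{rem:end}
The exact endpoint would require, in effect, $K=1$. Our waves live for only a fraction $1/\ka$ of a turnover time and must be correspondingly strong, which makes $K$ a multiple of $\ka$.
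\end{rem}

\subsection{Summary}

Section~\ref{sec:glue} converts an SQG--Reynolds flow into a chain. Section~\ref{sec:convex} defines two waves and the mean flow that they drive, and it produces the arc (ii). Section~\ref{sec:errors} estimates the stress that remains while the waves are present. The gluing step turns that stress into the arcs (i). The theorems are deduced in Section~\ref{sec:thms}. The appendix contains the divergence form of the nonlinearity and the local theory.

\section{The gluing step}\label{sec:glue}

We use the following local theory, which is proved in Section~\ref{sec:exist}.

\begin{prop}\label{prop:local}
There is $c_0>0$ such that the following hold whenever $r\le1\le A$, the interval $I$ has length $|I|\le c_0r/A$, and $t_0$ is either endpoint of $I$.
\begin{enumerate}[label=\rm(\alph*)]
\item If $f$ and $F$ have mean zero and $|f|_r+\int_I|F|_r\,dt\le A$, then \eqref{eq:diss} with right hand side $F$ has a solution on $I$ with $\theta(t_0)=f$ and $|\theta|_{r/2}\le2A$.
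\item Let $(\theta_1,R_1)$ and $(\theta_2,R_2)$ be SQG--Reynolds flows on $I$ with $|\theta_i|_r\le A$ and $(\theta_1-\theta_2)(t_0)=\dd J_0$. Then $\theta_1-\theta_2=\dd J$ on $I$ for a tensor $J$ with
\[
\Big\|J(t)-J_0-\int_{t_0}^t(R_1-R_2)\Big\|_{r/2}\ls\frac{A|I|}{r}\Big(\|J_0\|_r+\int_I\|R_1-R_2\|_r\,dt\Big).
\]
\item If $\|u\|_r\le A$, then $\pr_t\psi+u\cdot\nb\psi=G$, $\psi(t_0)=0$, has a solution on $I$ with $\|\psi\|_{r/2}\ls\int_I\|G\|_r\,dt$.
\end{enumerate}
\end{prop}

We fix $c_1=c_0/8$.

\begin{lem}[Gluing]\label{lem:glue}
Let $r\le1\le A$. Let $(\theta,R)$ be an SQG--Reynolds flow on an interval $[t_0,t_1]$ of length at least $c_1r/A$, with
\[
|\theta|_r\le A,\qquad\|R\|_r\le\varepsilon A^2r .
\]
Then there is a chain of $(r/4,2A,C\varepsilon)$-arcs on $[t_0,t_1]$ with initial state $\theta(t_0)$ and final state $\theta(t_1)$. The solution of each arc differs from $\theta$ by $\dd Y$, where $\|Y\|_{r/4}\ls\varepsilon Ar^2$.
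\end{lem}

\begin{proof}
Divide $[t_0,t_1]$ into intervals $I_j$ of length between $c_1r/A$ and $2c_1r/A$. By Proposition~\ref{prop:local}(a), there is a solution $\theta_j$ on $I_j$ that agrees with $\theta$ at the right endpoint and has $|\theta_j|_{r/2}\le2A$. Since $|I_j|\le c_0(r/2)/(2A)$, part (b) applies and gives $\theta-\theta_j=\dd J_j$ with
\[
\|J_j\|_{r/4}\ls|I_j|\,\varepsilon A^2r\ls\varepsilon Ar^2 .
\]
The $j$th arc consists of $I_j$, $\theta_j$ and the value of $J_j$ at the left endpoint of $I_j$.
\end{proof}

\section{Convex integration}\label{sec:convex}

Fix an arc as in the Main Lemma, and write $u=T\theta$. In this section and the next, \emph{implicit constants do not depend on $\ka$}. We take $\ka$ large finitely many times. In particular we assume $\ka\ge6/c_1$, which gives $6\tau\le t_1-t_0$. All functions are considered on the interval $[t_0,t_0+2\tau]$.

Choose an integer $\la$ and define $N$ by
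\begin{equation}\label{eq:param}
\frac{\ka}{\rho\ell}\le\la\le\frac{2\ka}{\rho\ell},\qquad N=\la\ell .
\end{equation}
Then $N\ge\ka/\rho\ge\ka$. We may therefore assume $2/\la\le\ell/64$.

\subsection{Amplitudes and phases}

Let
\[
M(p)=-|p|^{-3}\,p^\perp\odot p,\qquad p_1=(1,0),\qquad p_2=(1,1).
\]
The matrix $M(p_1)$ is off-diagonal and $M(p_2)$ is diagonal, so they form a basis of the symmetric trace-free matrices. Hence $J=J_1M(p_1)+J_2M(p_2)$ with scalar functions $J_i$ satisfying $\|J_i\|_\ell\le C_1\rho A\ell^2$. Define the time independent amplitudes
\[
a_i=\Big(\frac\la\tau\big(2C_1\rho A\ell^2+J_i\big)\Big)^{1/2}.
\]
On the strip $|y|<\ell$ the expression under the root has positive real part, so $a_i$ is holomorphic there. Since $\la\rho A\ell^2/\tau\le2\ka^2A^2$, we have
\begin{equation}\label{eq:amp}
\|a_i\|_\ell\ls\ka A,\qquad\|\nb a_i\|_{\ell/2}\ls\ka A/\ell .
\end{equation}

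Let $\varphi_i=p_i\cdot x+\psi_i$ solve $\pr_t\varphi_i+u\cdot\nb\varphi_i=0$ with $\psi_i(t_0)=0$. Proposition~\ref{prop:local}(c), with $G=-p_i\cdot u$, gives $\|\psi_i\|_{\ell/2}\ls\tau A=\ell/\ka$. Therefore
\begin{equation}\label{eq:phase}
\|\nb\varphi_i-p_i\|_{\ell/4}\ls\ka^{-1},\qquad\|\nb^2\varphi_i\|_{\ell/4}\ls(\ka\ell)^{-1}.
\end{equation}
The function $M$ extends holomorphically to a complex neighborhood of $p_i$. For large $\ka$ it follows that $M(\nb\varphi_i)$ is holomorphic on $|y|<\ell/4$, that $\|M(\nb\varphi_i)-M(p_i)\|_{\ell/4}\ls\ka^{-1}$, and that $|\nb\varphi_i-p_i|\le1/4$ on $\T^2$.

Fix $g\in C_c^\infty(0,1)$ with $\int g^2=1$, and put $g_i(t)=g\big((t-t_0)/\tau-i+1\big)$ for $i=1,2$. These cutoffs have disjoint supports, and $\int g_i^2\,dt=\tau$. The mean stress of the waves will be
\[
S=\frac1\la\sum_{i=1}^2g_i^2a_i^2M(\nb\varphi_i).
\]
By the definition of $a_i$,
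\begin{equation}\label{eq:S}
\int_{t_0}^{t_0+2\tau}\|S\|_{\ell/4}\,dt\ls\rho A\ell^2,\qquad
\Big\|\int_{t_0}^{t_0+2\tau}S\,dt-J-Z\Big\|_{\ell/4}\ls\frac{\rho A\ell^2}{\ka},
\end{equation}
where $Z=2C_1\rho A\ell^2\,(M(p_1)+M(p_2))$ is a constant matrix.

\subsection{The mean flow and the postponed jump}\label{sec:mean}

Let $\bar\theta$ solve
\begin{equation}\label{eq:mean}
\pr_t\bar\theta+\NN(\bar\theta,\bar\theta)+\nu|\nb|^\ga\bar\theta=-\dd S,\qquad\bar\theta(t_0)=\theta(t_0)+\dd J .
\end{equation}
The tensor $S$ was defined from $\theta$ alone, so this is an equation with a given force. By \eqref{eq:mult}, \eqref{eq:S} and $\rho\le1$,
\[
|\bar\theta(t_0)|_{\ell/8}+\int|\dd S|_{\ell/8}\,dt\ls A .
\]
For large $\ka$, Proposition~\ref{prop:local}(a) provides $\bar\theta$ on $[t_0,t_0+2\tau]$, with
\begin{equation}\label{eq:bar}
|\bar\theta|_{\ell/16}\ls A .
\end{equation}
Part (b), applied to $(\bar\theta,-S)$ and $(\theta,0)$, gives $\bar\theta-\theta=\dd Y$ with
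\[
\Big\|Y(t)-J+\int_{t_0}^tS\Big\|_{\ell/32}\ls\frac{\rho A\ell^2}{\ka}.
\]
We draw two conclusions. First, by \eqref{eq:S} and \eqref{eq:mult},
\begin{equation}\label{eq:Y}
\|Y\|_{\ell/32}\ls\rho A\ell^2,\qquad|\bar\theta-\theta|_{\ell/64}\ls\rho A .
\end{equation}
Second, the tensor $J^\flat=Y(t_0+2\tau)+Z$ satisfies $\|J^\flat\|_{\ell/32}\ls\rho A\ell^2/\ka$. For large $\ka$ this is at most $\rho A(\ell/32)^2$. The interval $[t_0+2\tau,t_1]$ has length at least $c_1\ell/(2A)$. Hence $([t_0+2\tau,t_1],\theta,J^\flat)$ is an $(\ell/32,A,\rho)$-arc. Since $\dd Z=0$, its initial state is $\bar\theta(t_0+2\tau)$. This is the arc (ii).

\subsection{The waves}\label{sec:waves}

Choose a real $\chi_i\in C_c^\infty(B(p_i,1/2))$ equal to $1$ on the closed ball of radius $1/4$ about $p_i$. Let $\Pi_i$ be the multiplier with symbol $\chi_i(\xi/\la)$. Set
\[
w_i=a_ie^{i\la\varphi_i},\qquad\Theta=\sum_{i=1}^2g_i\big(\Pi_iw_i+\overline{\Pi_iw_i}\big).
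\]
The functions $w_i$ are periodic because $\la$ is an integer. The conjugate is taken on $\T^2$ and then extended holomorphically.

Since $\varphi_i$ is real on $\T^2$, \eqref{eq:phase} gives $|\operatorname{Im}\varphi_i|\ls1/\la$ for $|y|<2/\la$. The kernels of $\Pi_i$, $T\Pi_i$ and $\la^2\RR\Pi_i$ are bounded in $L^1$. Consequently
\begin{equation}\label{eq:wave}
\|w_i\|_{2/\la}+\la^{-1}\|\nb w_i\|_{2/\la}+|\Theta|_{2/\la}+\la^2\|\RR\Theta\|_{2/\la}\ls\ka A .
\end{equation}
The frequencies of $\Theta$ lie in $\la/2\le|\xi|\le2\la$, and $\Theta$ vanishes at $t_0$ and at $t_0+2\tau$.

\section{The error terms in the convex integration step}\label{sec:errors}

Write $\bar\theta=\bar\theta_\lo+\bar\theta_\hi$, where $\bar\theta_\lo=P_{\le j}\bar\theta$ and $\la/16<2^j\le\la/8$. By \eqref{eq:bar} and \eqref{eq:LP},
\begin{equation}\label{eq:lohi}
|\bar\theta_\hi|_{2/\la}\ls A/N,\qquad\|\nb\bar\theta_\lo\|_{2/\la}+\|\nb T\bar\theta_\lo\|_{2/\la}\ls A/\ell .
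\end{equation}
Section~\ref{sec:div} provides tensor valued bilinear operators $Q$ and $\BB$ such that
\[
\NN(f,f')=\dd Q(f,f'),\qquad2\NN(f,\dd Y)=\dd\BB(f,Y).
\]
By \eqref{eq:mean}, the pair $(\bar\theta+\Theta,R)$ is an SQG--Reynolds flow if $R=R_T+R_M+R_S$, where
\begin{align*}
R_T&=\RR F,\qquad F=\pr_t\Theta+T\bar\theta_\lo\cdot\nb\Theta+T\Theta\cdot\nb\bar\theta_\lo+\nu|\nb|^\ga\Theta,\\
R_M&=\BB(\bar\theta_\hi,\RR\Theta),\\
R_S&=Q(\Theta,\Theta)-S .
\end{align*}
We show that each of the three terms obeys the bound
\begin{equation}\label{eq:goal}
\|R\|_{1/\la}\ls\frac{\ka^2A^2}{\la N}.
\end{equation}

\subsection{The transport error}

The function $F$ has frequencies in $\la/4\le|\xi|\le3\la$, so $\|R_T\|_{1/\la}\ls\la^{-2}\|F\|_{1/\la}$. It is therefore enough to prove
\begin{equation}\label{eq:F}
\|F\|_{1/\la}\ls\ka^2A^2/\ell .
\end{equation}
All norms in this subsection are $\|\cdot\|_{1/\la}$.

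By \eqref{eq:wave} and \eqref{eq:lohi}, the term $T\Theta\cdot\nb\bar\theta_\lo$ has size $O(\ka A^2/\ell)$. The dissipation has size $O(\la\ka A)=O(\ka^2A/(\rho\ell))$, which is acceptable because $\rho A\ge1$. The terms containing $g_i'$ have size $O(\ka A/\tau)=O(\ka^2A^2/\ell)$.

For the remaining terms, put $u_\lo=T\bar\theta_\lo$. The amplitude does not depend on time and the phase is transported by $u$, so $(\pr_t+u\cdot\nb)w_i=(u\cdot\nb a_i)e^{i\la\varphi_i}$. Hence
\[
(\pr_t+u_\lo\cdot\nb)\Pi_iw_i=\Pi_i\big[(u\cdot\nb a_i)e^{i\la\varphi_i}\big]+[u_\lo\cdot\nb,\Pi_i]w_i+\Pi_i\big[(u_\lo-u)\cdot\nb w_i\big].
\]
The first term is $O(\ka A^2/\ell)$ by \eqref{eq:amp}. If $K_\la$ denotes the kernel of $\Pi_i$ on $\R^2$, the second term at a point $z$ of the strip equals
\[
\int K_\la(h)\,\big(u_\lo(z)-u_\lo(z-h)\big)\cdot\nb w_i(z-h)\,dh .
\]
It is $O(\la^{-1}\|\nb u_\lo\|\,\|\nb w_i\|)=O(\ka A^2/\ell)$. For the third term, \eqref{eq:Y} and \eqref{eq:lohi} give $\|u_\lo-u\|\ls\rho A+A/N\ls\rho A$. By \eqref{eq:param}, this term is $O(\rho A\cdot\la\ka A)=O(\ka^2A^2/\ell)$. This proves \eqref{eq:F}.

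\subsection{The high frequency part of the mean flow}

By Lemma~\ref{lem:B}, \eqref{eq:lohi} and \eqref{eq:wave},
\[
\|R_M\|_{1/\la}\ls\la\,|\bar\theta_\hi|_{1/\la}\,\|\RR\Theta\|_{2/\la}\ls\frac{\ka A^2}{\la N}.
\]

\subsection{The stress error}

At each time at most one of the $g_i$ is nonzero, and we drop the index $i$. Write $w_\pm=ae^{\pm i\la\varphi}$, and let $\Pi_\pm$ have symbol $\chi(\pm\xi/\la)$, where $\chi$ now stands for $\chi_i$. Then $\Theta=g\,(\Pi_+w_++\Pi_-w_-)$.

Fix $z=x+iy$ with $|y|<1/\la$, and let $p=\nb\varphi(x)$, which is a real vector. We claim that for all $h\in\R^2$,
\begin{equation}\label{eq:micro}
\big|w_\pm(z-h/\la)-w_\pm(z)e^{\mp ip\cdot h}\big|\ls\frac{\ka A}{N}(1+|h|)^2 .
\end{equation}
Indeed, the derivative of $\sigma\mapsto w_\pm(z-\sigma h/\la)e^{\pm i\sigma p\cdot h}$ is a factor of bounded modulus times
\[
\la^{-1}h\cdot\nb a\pm ia\,h\cdot(\nb\varphi-p),
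\]
evaluated at $z-\sigma h/\la$. By \eqref{eq:phase}, $|\nb\varphi-p|\ls(1+|h|)/N$ at that point for $0\le\sigma\le1$. Now \eqref{eq:amp} gives \eqref{eq:micro}.

The symbol $q(\xi,\eta)$ of $Q$, given in \eqref{eq:q}, is homogeneous of degree $-1$ and smooth for $\xi,\eta\ne0$. For signs $\epsilon,\epsilon'$ we therefore have
\[
Q(\Pi_\epsilon w_\epsilon,\Pi_{\epsilon'}w_{\epsilon'})(z)=\frac1\la\iint\mathcal K(h,h')\,w_\epsilon(z-h/\la)\,w_{\epsilon'}(z-h'/\la)\,dh\,dh',
\]
where $\mathcal K$ is the Schwartz function with Fourier transform $q(\xi,\eta)\chi(\epsilon\xi)\chi(\epsilon'\eta)$. Inserting \eqref{eq:micro} and using $\chi(p)=1$, we find
\[
Q(\Pi_\epsilon w_\epsilon,\Pi_{\epsilon'}w_{\epsilon'})(z)=\frac1\la\,q(\epsilon p,\epsilon'p)\,w_\epsilon(z)w_{\epsilon'}(z)+O\Big(\frac{\ka^2A^2}{\la N}\Big).
\]
Formula \eqref{eq:q} shows that $q(p,p)=q(-p,-p)=0$ and $q(p,-p)=q(-p,p)=\frac12M(p)$. Also $w_+w_-=a^2$. Summing over the four pairs of signs,
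\[
Q(\Theta,\Theta)(z)=\frac1\la\,g^2a(z)^2M(\nb\varphi(x))+O\Big(\frac{\ka^2A^2}{\la N}\Big).
\]
Finally $|M(\nb\varphi(z))-M(\nb\varphi(x))|\ls|y|/\ell\le1/N$ by \eqref{eq:phase}. The main term may thus be replaced by $S(z)$, and $R_S$ satisfies \eqref{eq:goal}.

\subsection{Proof of the Main Lemma}

By \eqref{eq:bar} and \eqref{eq:wave}, $|\bar\theta+\Theta|_{1/\la}\le C_2\ka A$ for a constant $C_2\ge1$ independent of $\ka$. In view of \eqref{eq:goal}, Lemma~\ref{lem:glue} applies to $(\bar\theta+\Theta,R)$ on $[t_0,t_0+2\tau]$, with radius $1/\la$, amplitude $C_2\ka A$ and $\varepsilon=C/N$. The interval is long enough because $\tau=N/(\la\ka A)$.

We obtain a chain of $(\ell',KA,C'/N)$-arcs, where
\[
\ell'=\frac1{4\la},\qquad K=2C_2\ka,
\]
and $C'$ is independent of $\ka$. For large $\ka$ we have $C'/N\le C'\rho/\ka\le\rho/2$ and $\ell'\le\rho\ell/(4\ka)\le\rho\ell/32$. We now fix $\ka$.

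Since $\Theta$ vanishes at both ends of the interval, this chain leads from $\theta(t_0)+\dd J$ to $\bar\theta(t_0+2\tau)$. The latter is the initial state of the arc (ii) found in Section~\ref{sec:mean}. For \eqref{eq:incr}, take $Y$ from \eqref{eq:Y}, and let $Y'$ be the sum of $\RR\Theta$ and the tensor supplied by Lemma~\ref{lem:glue}. The bound for $Y'$ follows from \eqref{eq:wave} and that lemma. \qed

\section{The Main Lemma implies the main theorems}\label{sec:thms}

From here on, implicit constants may depend on $\ka$ and $K$. We first show that every arc can be replaced by a weak solution.

\begin{thm}[Approximation]\label{thm:approx}
There is a constant $B_0$ such that the following holds. Let $(I,\theta,J)$ be an $(\ell,A,\rho)$-arc satisfying \eqref{eq:adm}. Then there is a weak solution $\theta^\infty$ on $I$, with $|\nb|^{-1/2}\theta^\infty$ continuous, that leads from the initial state of the arc to its final state. It satisfies
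\begin{align}
\||\nb|^{-1/2}(\theta^\infty-\theta)\|_0&\ls A(\rho\ell)^{1/2},\label{eq:app1}\\
\|P_k(\theta^\infty-\theta)\|_0&\ls A\cdot\begin{cases}(2^k\ell)^2,&2^k\ell\le1,\\ \exp\big(B_0\sqrt{\log(2^k\ell)}\big),&2^k\ell\ge1,\end{cases}\label{eq:app2}
\end{align}
and it is smooth on an open set of times of full measure.
\end{thm}

\begin{proof}
The zeroth chain is the given arc. The $(n+1)$st chain is obtained by applying the Main Lemma to every arc of the $n$th. Let $\theta^{(n)}$ equal the solution of each arc of the $n$th chain on the corresponding interval, taken open on the left. At the left endpoint of $I$, let $\theta^{(n)}$ equal the initial state.

The \emph{generation} of an arc is the number $g$ of steps of type (i) that led to it. An arc of generation $g$ in the $n$th chain has parameters
\begin{equation}\label{eq:gen}
A_g=K^gA,\qquad\rho_g=2^{-g}\rho,\qquad\tilde\ell\le32^{-n}\,2^{-g(g-1)/2}\,\ell .
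\end{equation}
In particular $A_g^2\tilde\ell\ls32^{-n}A^2\ell$, uniformly in $g$.

\emph{Convergence.} By \eqref{eq:incr} and \eqref{eq:bump}, refining such an arc changes $|\nb|^{-1/2}\theta^{(n)}$ on its interval by at most
\begin{equation}\label{eq:change}
C\big(\rho_gA_g\tilde\ell^{1/2}+A_{g+1}(\rho_g\tilde\ell)^{1/2}\big)\ls A_g(\rho_g\tilde\ell)^{1/2}\ls32^{-n/2}A(\rho\ell)^{1/2}.
\end{equation}
The jump of $|\nb|^{-1/2}\theta^{(n)}$ at the start of the arc obeys the same bound. Hence $|\nb|^{-1/2}\theta^{(n)}$ converges uniformly to a continuous function $|\nb|^{-1/2}\theta^\infty$. The limit has the required values at the endpoints, and \eqref{eq:app1} holds.

\emph{The equation.} In the interior of $I$, the function $\theta^{(n)}$ solves \eqref{eq:diss} up to a sum of terms $-\dd\tilde J$ times Dirac masses in time, at most one for each arc $(\tilde I,\tilde\theta,\tilde J)$. Since $|\tilde I|\ge c_1\tilde\ell/A_g$,
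\[
\sum\|\tilde J\|_0\le\sum A_g\tilde\ell^2\le c_1^{-1}\sum|\tilde I|\,A_g^2\tilde\ell\ls32^{-n}A^2\ell\,|I|\longrightarrow0 .
\]
As $\theta^{(n)}\to\theta^\infty$ in $H^{-1/2}$ uniformly in time, $\theta^\infty$ is a weak solution.

\emph{Regularity.} Fix a time $t$ other than the left endpoint of $I$, and follow the nested arcs that contain it. A step of type (ii) does not change the value at $t$. Therefore $\theta^\infty(t)-\theta(t)$ is a sum of at most one increment $\dd(Y+Y')$ for each generation $g\ge0$. By \eqref{eq:incr} and \eqref{eq:gen}, each of the two tensors satisfies the hypothesis of \eqref{eq:bump} with some $a\ls K^gA$ and some $r\le2^{-g(g-1)/2}\ell$. Writing $\sigma=2^k\ell$, we get
\[
\|P_k(\theta^\infty-\theta)(t)\|_0\ls A\sum_{g\ge0}K^g\min\{1,\,2^{-g(g-1)}\sigma^2\}.
\]
If $\sigma\le1$, the sum is $O(\sigma^2)$. If $\sigma\ge1$, let $g_0$ be the least integer $g\ge1$ with $2^{g(g-1)}\ge\sigma^2$, so that $g_0\le2+\sqrt{2\log_2\sigma}$. The terms with $g\le g_0$ add up to $O(K^{g_0})$. The term $g=g_0+j$ is at most $K^{g_0}K^j2^{-j(j-1)}$, so the remaining terms also add up to $O(K^{g_0})$. This proves \eqref{eq:app2}, which extends to the left endpoint by continuity.

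\emph{Regular times.} Consider an arc and its successive descendants of type (ii). The intervals that they pass on to the next generation form an initial segment of total length $2\tau\sum_{j\ge0}32^{-j}\le3\tau$. This is at most half of the interval of the arc. On the rest of that interval, $\theta^\infty$ coincides with the smooth solution of the arc. Thus the arcs of generation $g$ cover a set of measure at most $2^{-g}|I|$, and almost every time has a neighborhood on which $\theta^\infty$ is smooth.
\end{proof}

Weak solutions on adjacent intervals that agree at the common endpoint form a weak solution on the union. Theorem~\ref{thm:approx} therefore applies to chains as well.

\subsection{The two-point problem}

We prove Theorem~\ref{thm:two} in three steps.

\emph{Leaving the state $f_0$.} Choose $D\ge1$ with $\|P_kf_0\|_0\le D\omega_k$, and set
\[
A_k=C_3D(k+1)\omega_k,\qquad\tau_k=c_12^{-k}/A_k,
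\]
where $C_3$ is a large constant. Then $\tau_{k+1}\le\tau_k/2$. By Bernstein's inequality,
\[
|P_{\le k}f_0|_{2^{-k}}\ls\sum_{j\le k}\|P_jf_0\|_0\le D(k+1)\omega_k,
\]
so the left side is at most $A_k$. Proposition~\ref{prop:local}(a) gives a solution $\theta_k$ on $[0,\tau_k]$ with datum $P_{\le k}f_0$ and $|\theta_k|_{2^{-k-1}}\le2A_k$.

On $[0,\tau_{k+1}]$ we apply part (b), with radius $2^{-k-2}$, amplitude $2A_{k+1}$ and $J_0=\RR P_{k+1}f_0$. It yields
\begin{equation}\label{eq:Jk}
\theta_{k+1}-\theta_k=\dd J_k,\qquad\|J_k\|_{2^{-k-3}}\ls2^{-2k}D\omega_k .
\end{equation}
If $C_3$ is large enough, then $([\tau_{k+1},\tau_k],\theta_k,J_k(\tau_{k+1}))$ is a $(2^{-k-3},2A_k,1)$-arc. It leads from $\theta_{k+1}(\tau_{k+1})$ to $\theta_k(\tau_k)$. Fix $k_0$ with $\tau_{k_0}\le t_*/3$, and apply Theorem~\ref{thm:approx} to these arcs for all $k\ge k_0$. The result is a weak solution $\theta$ on $(0,\tau_{k_0}]$.

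For $t\in[\tau_{k+1},\tau_k]$ and $k_0\le m\le k$ we have
\begin{equation}\label{eq:tele}
\theta(t)=\theta_m(t)+\sum_{i=m}^{k-1}\dd J_i(t)+\big(\theta(t)-\theta_k(t)\big).
\end{equation}
Take $m=k_0$. Then \eqref{eq:bump}, \eqref{eq:Jk} and \eqref{eq:app2} give
\[
\|P_j\theta(t)\|_0\ls A_{k_0}+\sum_{i\ge0}A_i2^{-2|i-j|}+A_k\min\{1,2^{2(j-k)}\}e^{B_0\sqrt j}\ls A_{k_0}+A_je^{B_0\sqrt j}.
\]
Here we used that $A_i$ is increasing and that $A_i\le(1+i-j)2^{s(i-j)}A_j$ for $i\ge j$. This is the bound in Theorem~\ref{thm:two}, with $B=B_0+1$.

For general $m$, \eqref{eq:tele}, \eqref{eq:bump} and \eqref{eq:app1} show that
\[
\||\nb|^{-1/2}(\theta-\theta_m)(t)\|_0\ls\sum_{i\ge m}A_i2^{-i/2}\qquad\text{for }0<t\le\tau_m .
\]
The right side tends to $0$ as $m\to\infty$ because $s<1/2$. For fixed $m$ we have $\theta_m(t)\to P_{\le m}f_0$ as $t\to0$. Also $|\nb|^{-1/2}P_{\le m}f_0\to|\nb|^{-1/2}f_0$ uniformly. Hence $|\nb|^{-1/2}\theta(t)\to|\nb|^{-1/2}f_0$ uniformly as $t\to0$. The state reached at time $\tau_{k_0}$ is analytic.

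\emph{Arriving at the state $f_1$.} The map $\theta(t)\mapsto-\theta(t_*-t)$ changes $\nu$ into $-\nu$, and both signs are allowed. The first step, applied to $-f_1$, therefore gives a solution with the same bounds on an interval $[t',t_*]$, $t'\ge2t_*/3$. It leads from an analytic state to $f_1$.

\emph{Joining two analytic states.} On $[\tau_{k_0},t']$, let $f$ be the path that is affine in time and joins the two analytic states. Put
\[
R=\RR\big(\pr_tf+\NN(f,f)+\nu|\nb|^\ga f\big).
\]
For some $r\in(0,1]$, both $|f|_r$ and $\|R\|_r$ are bounded. If $A$ is large enough, Lemma~\ref{lem:glue} applies with an arbitrarily small $\varepsilon$, and it gives a chain of $(r/4,2A,1)$-arcs between the two states. By Theorem~\ref{thm:approx}, this chain can be replaced by a weak solution satisfying \eqref{eq:border}. Concatenating the three pieces proves Theorem~\ref{thm:two}. \qed

\subsection{Borderline regularity}

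To prove Theorem~\ref{thm:main}, apply Theorem~\ref{thm:two} twice with $\omega_k=1$. Join $0$ to $\cos x_1$ on $[0,1]$, join $\cos x_1$ to $0$ on $[1,2]$, and extend the result by zero. The Hamiltonian vanishes at $t=0$ and is positive at $t=1$. By \eqref{eq:border},
\[
|v(t,x+h)-v(t,x)|\ls\sum_{k\ge0}\min\{1,2^k|h|\}\,2^{-k/2}e^{B\sqrt k}\ls|h|^{1/2}e^{B\sqrt{\log_2(1/|h|)}},
\]
which implies \eqref{eq:modulus}. The function $v$ is continuous in time with values in $C^0$ and bounded in every $C^\alpha$ with $\alpha<1/2$. By interpolation it is continuous in time with values in each of these spaces. \qed

\subsection{h-Principle}

Let $f$ be as in Theorem~\ref{thm:h}, and let $I\subset(0,t_*)$ be a compact interval whose interior contains the time support of $f$. Put
\[
f_n=P_{\le n}f,\qquad R_n=\RR\big(\pr_tf_n+\NN(f_n,f_n)+\nu|\nb|^\ga f_n\big),\qquad r=2^{-n},\qquad A=r^{-2/3}.
\]
The functions $f_n$, $Tf_n$ and $R_n$ are uniformly bounded and have frequencies of size $O(1/r)$. So there is $C_f\ge1$, independent of $n$, with $|f_n|_r+\|R_n\|_r\le C_f$.

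For large $n$, Lemma~\ref{lem:glue} applies on $I$ with $\varepsilon=C_f/(A^2r)=C_fr^{1/3}$. It gives a chain from $0$ to $0$. Its arcs satisfy \eqref{eq:adm}, because $\varepsilon\to0$ and $\varepsilon A\to\infty$. Let $\theta_n$ be the weak solution obtained from this chain by Theorem~\ref{thm:approx}, extended by zero. It satisfies \eqref{eq:border}.

By Lemma~\ref{lem:glue}, \eqref{eq:bump}, \eqref{eq:app1} and \eqref{eq:app2}, for fixed $k$ and large $n$ we have
\begin{align*}
\||\nb|^{-1/2}(\theta_n-f_n)\|_0&\ls\varepsilon Ar^{1/2}+A(\varepsilon r)^{1/2}\ls C_f,\\
\|P_k(\theta_n-f_n)\|_0&\ls A(2^kr)^2=2^{2k}r^{4/3}.
\end{align*}
Thus $|\nb|^{-1/2}\theta_n$ is bounded in $L^\infty_{t,x}$, and each of its spatial Fourier coefficients converges to that of $|\nb|^{-1/2}f$, uniformly in time. This proves Theorem~\ref{thm:h}. Since all the arguments were given for \eqref{eq:diss}, Theorem~\ref{thm:diss} is proved as well. \qed

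\appendix
\section{Appendix}

\subsection{The divergence form of the nonlinearity}\label{sec:div}

The symbol of $\NN$ is
\[
\frac{\xi^\perp\cdot\eta}{2}\Big(\frac1{|\eta|}-\frac1{|\xi|}\Big).
\]
Put $\zeta=\xi+\eta$. Then $2\,\xi^\perp\cdot\eta=\zeta\cdot(\xi-\eta)^\perp$ and $|\xi|^2-|\eta|^2=\zeta\cdot(\xi-\eta)$. Hence $\NN(f,f')=\dd Q(f,f')$, where $Q$ is the symmetric bilinear multiplier with the trace-free symbol
\begin{equation}\label{eq:q}
q(\xi,\eta)=-\frac{(\xi-\eta)^\perp\odot(\xi-\eta)}{4|\xi||\eta|(|\xi|+|\eta|)} .
\end{equation}
For nonzero $\xi,\eta\in\Z^2$ we have
\[
|q(\xi,\eta)|\ls\min\{|\xi|,|\eta|\}^{-1}\le(1+|\zeta|)^{1/2}(|\xi||\eta|)^{-1/2}.
\]
By the Cauchy--Schwarz inequality, the Fourier coefficient of $\NN(f,f')$ at $\zeta$ is $O(|\zeta|^{5/2}\|f\|_{H^{-1/2}}\|f'\|_{H^{-1/2}})$. This gives the extension used in the definition of a weak solution.

The operator $Q$ has poor bounds when the two frequencies are of different sizes. The next lemma repairs this.

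\begin{lem}\label{lem:B}
There is a tensor valued bilinear operator $\BB$ such that, for every scalar $f$ of mean zero and every tensor $Y$, we have $\dd\BB(f,Y)=2\NN(f,\dd Y)$ and
\[
\|\BB(f,Y)\|_{r'}\ls\frac{|f|_{r'}\|Y\|_r}{r-r'},\qquad0<r'<r\le1 .
\]
\end{lem}

\begin{proof}
Let $\delta_k=P_k\dd Y$ and $d=r-r'$. By \eqref{eq:LP}, $|\delta_k|_{r'}\ls2^{2k}(1+2^kd)^{-2}\|Y\|_r$. Define
\[
\BB(f,Y)=2\sum_{k\ge0}\Big(\RR\,\NN(P_{\le k-4}f,\delta_k)+\sum_{|j-k|\le3}Q(P_jf,\delta_k)+\sum_{j\ge k+4}\RR\,\NN(P_jf,\delta_k)\Big).
\]
The divergence identity is immediate.

In the first term, $\NN(P_{\le k-4}f,\delta_k)$ is the divergence of a sum of products with frequencies of size $2^k$. On such frequencies, $\RR\operatorname{div}$ has a kernel of $L^1$ norm $O(2^{-k})$. The first term is therefore $O(2^{-k}|f|_{r'}|\delta_k|_{r'})$ in the norm $\|\cdot\|_{r'}$. In the same way, the $j$th term of the last sum is $O(2^{-j}|f|_{r'}|\delta_k|_{r'})$.

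In the middle sum both frequencies have size $2^k$. There $q$ is smooth and homogeneous of degree $-1$, so $Q$ is given by a bilinear kernel of $L^1$ norm $O(2^{-k})$. Altogether
\[
\|\BB(f,Y)\|_{r'}\ls|f|_{r'}\|Y\|_r\sum_{k\ge0}2^k(1+2^kd)^{-2}\ls d^{-1}|f|_{r'}\|Y\|_r .\qedhere
\]
\end{proof}

\subsection{Existence and stability of analytic solutions}\label{sec:exist}

We prove Proposition~\ref{prop:local}. The operators $\operatorname{div}$ and $T\operatorname{div}$ have degree one. So \eqref{eq:mult} gives, for $\sigma'<\sigma\le1$,
\begin{equation}\label{eq:CK}
|\NN(f,f')|_{\sigma'}\ls\frac{|f|_\sigma|f'|_\sigma}{\sigma-\sigma'},\qquad
\big\||\nb|^\ga f\big\|_{\sigma'}\ls\frac{\|f\|_\sigma}{\sigma-\sigma'} .
\end{equation}

\emph{Part (a).} We use Nishida's form of the abstract Cauchy--Kovalevskaya theorem \cite{Nishida}, which states the following. Let $(X_\sigma)_{0<\sigma<1}$ be Banach spaces with $X_\sigma\subset X_{\sigma'}$ and $\|\cdot\|_{X_{\sigma'}}\le\|\cdot\|_{X_\sigma}$ for $\sigma'<\sigma$. Suppose that for all $\sigma'<\sigma$, the map $G(t,v)$ is continuous from $[-1,1]\times\{\|v\|_{X_\sigma}<1\}$ into $X_{\sigma'}$, and that
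\[
\|G(t,v)-G(t,v')\|_{X_{\sigma'}}\le\frac{C\|v-v'\|_{X_\sigma}}{\sigma-\sigma'},\qquad\|G(t,0)\|_{X_\sigma}\le\frac{C}{1-\sigma}.
\]
Then there is $c>0$, depending only on $C$, such that $\dot v=G(t,v)$, $v(0)=0$, has a solution which is $C^1$ into $X_\sigma$ and has $\|v\|_{X_\sigma}<1$ for $|t|<c(1-\sigma)$.

Let $\theta_{\rm lin}=f+\int_{t_0}^tF$, extended outside $I$ by its values at the endpoints. Then $|\theta_{\rm lin}|_r\le A$. Write $\theta=\theta_{\rm lin}+Av$, measure time from $t_0$ in units of $r/A$, and let $X_\sigma$ have the norm $|\cdot|_{\sigma r}$. By \eqref{eq:CK} and $|\nu|\le1\le A$, the equation for $v$ satisfies the hypotheses with a fixed constant $C$. Taking $\sigma=1/2$ proves (a).

\emph{Linear equations.} Let $L(t)$ be linear operators with $\|L(t)Y\|_{\sigma'}\le CA(\sigma-\sigma')^{-1}\|Y\|_\sigma$ for $\sigma'<\sigma\le r$. Consider the equation
\[
Y(t)=Y_0(t)+\int_{t_0}^tL(t')Y(t')\,dt'.
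\]
Its Neumann series has an $n$th term containing $n$ factors of $L$. We allow each factor to reduce the radius by $r/(2n)$. In the norm $\|\cdot\|_{r/2}$, the $n$th term is then at most
\[
\frac{|I|^n}{n!}\Big(\frac{2nCA}{r}\Big)^n\sup_t\|Y_0\|_r\le\Big(\frac{2eCA|I|}{r}\Big)^n\sup_t\|Y_0\|_r .
\]
If $c_0$ is small, the series converges to a solution, and
\begin{equation}\label{eq:ovs}
\|Y-Y_0\|_{r/2}\ls\frac{A|I|}{r}\sup_t\|Y_0\|_r .
\end{equation}
The same estimate, used on successive short intervals, shows that a solution is unique among those bounded on any fixed strip. All of this holds equally for the norms $|\cdot|_\sigma$.

\emph{Part (c).} Apply \eqref{eq:ovs} with $L=-u\cdot\nb$ and $Y_0=\int_{t_0}^tG$.

\emph{Part (b).} Let $\theta_{\rm av}=(\theta_1+\theta_2)/2$ and $\delta=\theta_1-\theta_2$. Then
\begin{equation}\label{eq:delta}
\pr_t\delta+2\NN(\theta_{\rm av},\delta)+\nu|\nb|^\ga\delta=\dd(R_1-R_2).
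\end{equation}
Define the tensor $J$ by
\[
\pr_tJ+\BB(\theta_{\rm av},J)+\nu|\nb|^\ga J=R_1-R_2,\qquad J(t_0)=J_0 .
\]
By Lemma~\ref{lem:B} and \eqref{eq:CK}, this is a linear equation of the type just considered, with $Y_0=J_0+\int_{t_0}^t(R_1-R_2)$. So $J$ exists, and \eqref{eq:ovs} is the estimate claimed in (b). The function $\dd J$ solves \eqref{eq:delta}, has the same value as $\delta$ at $t_0$, and is bounded in $|\cdot|_{r/4}$. By \eqref{eq:CK}, the uniqueness statement above applies to \eqref{eq:delta}. Hence $\delta=\dd J$. \qed

\end{document}
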